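\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\parskip \medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\bP{\mathbb{P}}
\def\bQ{\mathbb{Q}}
\def\bE{\mathbb{E}}
\def\cR{\mathcal{R}}
\def\cT{\mathcal{T}}
\def\cX{\mathcal{X}}
\def\cE{\mathcal{E}}
\def\cI{\mathcal{I}}
\def\cJ{\mathcal{J}}
\def\cH{\mathcal{H}}
\def\cF{\mathcal{F}}
\def\cM{\mathcal{M}}
\def\sM{\mathsf{M}}
\def\eps{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}
\title{\bf Large Deviations for Ranges and Intersections of Branching Random Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the exact exponential cost of two deviations of critical branching random walks on $\Z^d$, $d\ge5$. In the first, a walk indexed by a tree with $n$ vertices visits too few sites, by a constant factor. In the second, $p>d/(d-4)$ independent walks have more than $t$ sites in common. The speeds are $n^{1-4/d}$ and $t^{1-4/d}$, and the constants solve variational problems for the functional $\int(\Delta\rho)^2/\rho$. Nearly $t$ of the common sites lie in one box of volume of order $t$. We also find the tail exponent when $p=d/(d-4)$. For two walks in dimension eight it is $1/2$, which answers a question of Asselah and Schapira \cite{AS24}. The proofs carry over to trees the localization scheme of \cite{AS23}.\\

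\noindent\underline{Keywords and phrases:} Branching Random Walk; Range; Intersections; Large Deviations.\\
MSC 2020 \underline{subject classifications:} Primary 60F10, 60J80.
\end{abstract}

\section{Introduction}
\subsection{Overview and results}
Dvoretzky and Erd\H os \cite{DE} showed in 1951 that a transient random walk discovers new sites at a positive rate. The cost of lowering this rate was found fifty years later, for the Wiener sausage, by van den Berg, Bolthausen and den Hollander \cite{BBH01}. The path folds into a region whose volume is comparable to its duration, and fills it like a Swiss cheese. The same picture describes large intersections in finite time \cite{BBH04}, and Asselah and Schapira \cite{AS23} extended the latter result to two infinite random walks. Here we solve both problems when time is replaced by a critical random tree.

Let $\cT$ be a Galton--Watson tree whose offspring law $\mu$ has mean one, variance $\sigma^2>0$, and a finite exponential moment. Let $(S_v)_{v\in\cT}$ be the simple random walk on $\Z^d$ indexed by $\cT$ and started at the origin, and let $\cR:=\{S_v:v\in\cT\}$ be its range. We assume $d\ge5$ throughout. For independent copies $\cR^1,\cR^2,\dots$ of $\cR$, set
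$$\cX_p:=\cR^1\cap\dots\cap\cR^p.$$

Le Gall and Lin \cite{LGL} proved that, given $|\cT|=n$, the ratio $|\cR|/n$ converges in probability to a positive constant. Hitting probabilities were studied by Zhu \cite{Zhu}, and local times by Angel, Hutchcroft and J\'arai \cite{AHJ}. Asselah, Schapira and Sousi \cite{ASS} obtained exponential moment bounds, and pointed to the deviations of the range and of intersections as problems to be treated next. For intersections, it was then proved in \cite{AS24} that if $p>\frac d{d-4}$, and $d=7$ or $d\ge9$,
\begin{equation}\label{known1}
\exp(-c_1t^{1-\frac4d})\le\bP(|\cX_p|>t)\le\exp(-c_2t^{1-\frac4d}).
\end{equation}
For $d\in\{5,6,8\}$ the upper bound of \cite{AS24} has $t/\log t$ in place of $t$. For two walks in dimension eight the same paper gives
\begin{equation}\label{known2}
\exp(-c_1t^{1/2})\le\bP(|\cX_2|>t)\le\exp(-c_2t^{1/3}),
\end{equation}
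and leaves the true exponent open. For the lower deviations of the range we know of no earlier result, even on the speed.

Our results involve one constant and one functional. Let $\cR_h$ be the set of sites visited by generations $0,\dots,h-1$. For a smooth, positive and integrable function $\rho$ on $\R^d$, set
\begin{equation}\label{def.E}
\kappa:=\lim_{h\to\infty}\frac{\bE|\cR_h|}h\in(0,1],\qquad
\cE(\rho):=\frac1{8d^2\sigma^2}\int_{\R^d}\frac{(\Delta\rho)^2}{\rho}.
\end{equation}
The limit exists by Lemma \ref{lem.hit}. The infima in the next two theorems are over such functions $\rho$. The size $n$ is always taken among the integers with $\bP(|\cT|=n)>0$. We also let $\Psi(x):=\kappa x-1+e^{-\kappa x}$.

\begin{theorem}\label{theo.range}
For every $b\in(0,\kappa)$,
$$\lim_{n\to\infty}-\frac1{n^{1-\frac4d}}\log\bP\big(|\cR|\le bn\ \big|\ |\cT|=n\big)=\cI(b):=\inf\Big\{\cE(\rho):\int\rho\le1,\ \int\Psi(\rho)\ge\kappa-b\Big\}.$$
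The function $\cI$ is positive, finite, continuous and strictly decreasing on $(0,\kappa)$. For $b>\kappa$, the corresponding limit for the event $\{|\cR|\ge bn\}$ is $+\infty$.
\end{theorem}
In particular $\kappa$ is the constant of Le Gall and Lin. The next result identifies the constant in \eqref{known1}, and removes the logarithm in dimensions five, six and eight.

\begin{theorem}\label{theo.inter}
Assume $p>\frac d{d-4}$. Then
$$\lim_{t\to\infty}-\frac1{t^{1-\frac4d}}\log\bP(|\cX_p|>t)=\cJ_p:=p\cdot\inf\Big\{\cE(\rho):\int(1-e^{-\kappa\rho})^p=1\Big\}\in(0,\infty).$$
\end{theorem}
The formulas can be read as follows. A region with occupation density $\rho$ has a fraction $1-e^{-\kappa\rho}$ of its sites visited. To maintain the density $\rho(\cdot/N)$ against diffusion, the tree changes its mean offspring number by $-\Delta\rho/(2dN^2\rho)$, and this has entropy $N^{d-4}\cE(\rho)$. So the cost is paid by the reproduction, whereas an ordinary walk pays for a drift.

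\begin{theorem}\label{theo.box}
Assume $p>\frac d{d-4}$. For every $\eps\in(0,1)$ there is $L>0$ such that
$$\lim_{t\to\infty}\bP\Big(\exists x\in\Z^d:\ \big|\cX_p\cap(x+[0,Lt^{1/d})^d)\big|>(1-\eps)t\ \Big|\ |\cX_p|>t\Big)=1.$$
\end{theorem}

The equality $p=\frac d{d-4}$ holds for $(d,p)=(8,2)$, $(6,3)$ and $(5,5)$. Our last result covers these cases, and shows that the lower bound in \eqref{known2} has the right exponent.

\begin{theorem}\label{theo.crit}
Assume $p=\frac d{d-4}$. There are $c_1,c_2>0$ such that \eqref{known1} holds for all large $t$.
\end{theorem}
We do not identify a constant in these three cases, and we do not treat trees conditioned to be infinite.

\subsection{Proof strategy}
The scheme is due to Asselah and Schapira \cite{AS23}. Sites are sorted according to the density of the range around them. An analysis over all scales shows that the dilute sites carry too small a potential to matter. The dense sites fit in a bounded number of boxes, and one can sum over the positions of these boxes because every walk has to visit them. Concavity of the speed then favors a single box. The multiscale step was already adapted to trees in \cite{AS24}. Three further ingredients are needed here.

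The first is an exponential moment bound which only asks that the potential of each dyadic shell be small, while \cite{ASS} asks it of the sum over all shells. This removes the losses in the upper bounds above.

The second replaces the surgery on excursions of \cite{AS23}. We show that a tree-graph bound on the probability of visiting several boxes survives an exponential tilt, up to a polynomial factor. Summing over positions then leaves the constant unchanged.

The third replaces the finite time result of \cite{BBH04}, which \cite{AS23} could quote and which has no counterpart for trees. We cut the tree into slices and follow the number of vacant sites with martingales. This expresses the range in terms of the occupation measure. We then prove large deviation bounds of Donsker--Varadhan type for that measure. The slices play the role of the time blocks of \cite{BBH01}. Related rate functions appear in \cite{DMS} for tree-indexed chains with finitely many states, and in \cite{FGK} for super-Brownian motion.

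\subsection{Organization}
Section \ref{sec.tools} contains the notation and four lemmas. Section \ref{sec.plan} states the five propositions on which the theorems rest. They are proved in Sections \ref{sec.cubes}--\ref{sec.ldp}, and the theorems are deduced in Section \ref{sec.theo}.

\section{Notation and main tools}\label{sec.tools}
\subsection{Notation and basic results}
Under $\bP_x$ the root is at $x$. We let $\ell(y)$ be the number of vertices at $y$, and $\ell_h(y)$ the number of those in generations less than $h$. For a function $f$ on $\Z^d$ we write $f(\Lambda):=\sum_{y\in\Lambda}f(y)$ and $\ell(f):=\sum_yf(y)\ell(y)$. The constants $c,C$ may change from line to line.

Let $P$ be the transition operator of simple random walk, $G_h:=\sum_{k<h}P^k\1_{\{0\}}$, and $G:=G_\infty$. By criticality, $\bE\ell_h=G_h$. Set $\jp x:=1+\|x\|$ and $H(x):=\jp x^{4-d}$. Since $G(x)$ is of order $\jp x^{2-d}$ (see \cite{LL}),
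\begin{equation}\label{green}
G*G\le CH,\quad G*\jp\cdot^{-4}\le C\jp\cdot^{-2},\quad G(\Lambda)\le C|\Lambda|^{2/d},\quad H(\Lambda)\le C|\Lambda|^{4/d}.
\end{equation}
We also use
\begin{equation}\label{smooth}
\|G_h(\cdot+y)-G_h\|_1\le C\|y\|\sqrt h,\qquad\sum_{\|y\|\ge r}G_h(y)\le Ch^3r^{-4}.
\end{equation}
The first bound holds because the laws at times $k$ and $k+1$ of walks started at neighboring sites are within $C/\sqrt{k+1}$ in total variation. The second is a fourth moment bound. Next,
\begin{equation}\label{three}
\sum_zG(x-z)G(z-y)G(z-y')\le C\big(G(x-y)+G(x-y')\big)H(y-y').
\end{equation}
Indeed, assume $r:=\|x-y\|\le\|x-y'\|$. The terms with $\|z-x\|\ge r/2$ are handled by $G*G\le CH$. The others contribute at most $Cr^2G(x-y)G(x-y')\le CG(x-y)H(y-y')$.

Let $\Phi$ be the generating function of $\mu$, which is analytic near $1$. There is $C_1$ such that for all small $a,b\ge0$,
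\begin{equation}\label{taylor}
e^a\Phi(1+b)\le1+b+2a+C_1b^2.
\end{equation}
By Kolmogorov's estimate, $\cT$ reaches generation $h$ with probability at most $C/h$. Finally, let $\xi_1,\xi_2,\dots$ be independent with law $\mu$. By \cite{Dw}, the probability that $z$ independent trees have $j$ vertices in total is
\begin{equation}\label{forest}
\frac zj\,\bP(\xi_1+\dots+\xi_j=j-z)\ge c\,j^{-3/2}e^{-Cz^2/j}.
\end{equation}
The inequality holds when $j$ is large, $1\le z\le cj$, and $j-z$ is a multiple of the span of $\mu$. It follows by tilting $\mu$ to have mean $1-z/j$ and using the local limit theorem. In particular, conditioning on $|\cT|=n$ costs only a polynomial factor.

\subsection{Preliminaries}
We start with a standard comparison principle.
\begin{lemma}\label{lem.super}
If $V:\Z^d\to\R$ and $g:\Z^d\to(0,\infty)$ satisfy $e^V\Phi(Pg)\le g$, then $\bE_x[e^{\ell(V)}]\le g(x)$ for all $x$.
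\end{lemma}
\begin{proof}
Let $g_h(x)$ be the expectation restricted to trees of height less than $h$. Then $g_0=0$ and $g_{h+1}=e^V\Phi(Pg_h)$. So $g_h\le g$ by induction, and $\cT$ is almost surely finite.
\end{proof}

Define the shells $\mathcal S_k(x):=\{y:2^k\le\jp{y-x}<2^{k+1}\}$, $k\ge0$. The next lemma is proved in \cite{ASS} under the stronger hypothesis $\|H*\varphi\|_\infty\le c_0$. Our proof uses a criterion of Kalton and Verbitsky \cite{KV} for solving quadratic equations.

\begin{lemma}\label{lem.shell}
There is $c_0>0$ with the following property. Let $\varphi\ge0$, and assume that for some $x$ one has $\|H*(\varphi\1_{\mathcal S_k(x)})\|_\infty\le c_0$ for all $k\ge0$. Then $\bE_y[e^{\ell(\varphi)}]\le2$ for all $y$.
\end{lemma}
\begin{proof}
Take $x=0$, and let $\varphi_k:=\varphi\1_{\mathcal S_k(0)}$ and $F_k:=G*\varphi_k$. The hypothesis and \eqref{three} give
$$F_k\le Cc_0,\qquad\|\varphi_k\|_1\le Cc_02^{k(d-4)},\qquad G*F_k^2\le Cc_0F_k.$$
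On $\mathcal S_m(0)$, the second bound yields
$$\sum_{|k-m|\ge2}F_k\le Cc_0\sum_k2^{k(d-4)}2^{-(d-2)\max(k,m)}\le Cc_04^{-m}.$$
Hence $F:=G*\varphi+c_0\jp\cdot^{-2}$ satisfies $F\le Cc_0$ and $F^2\le C\sum_kF_k^2+Cc_0^2\jp\cdot^{-4}$. With \eqref{green} we get $G*F^2\le Cc_0F$. So for $c_0$ small, $f:=G*(2\varphi+9C_1F^2)$ satisfies $Pf\le f\le3F\le1$, and
$$f=Pf+2\varphi+9C_1F^2\ge Pf+2\varphi+C_1(Pf)^2.$$
By \eqref{taylor}, Lemma \ref{lem.super} applies with $V=\varphi$ and $g=1+f$.
\end{proof}

For finite $\Lambda\subset\Z^d$ and $\alpha\ge0$, set
$$U_\alpha(\Lambda):=\sup_{x\in\Z^d}\sum_{y\in\Lambda}\jp{y-x}^{-\alpha}.$$
Such a supremum is attained in any box containing $\Lambda$, since projecting $x$ on the box reduces all the distances. Lemma \ref{lem.shell} implies that for all $x$, all $r>0$ and all $\alpha\in[0,4]$,
\begin{align}
&\bP\Big(\sum_y\ell(y)\jp{y-x}^{-4}>r\Big)\le2e^{-cr},\label{hardy}\\
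&\bP\Big(\sum_{y\in\Lambda}\ell(y)\jp{y-x}^{-\alpha}>r\,U_{\alpha+d-4}(\Lambda)\Big)\le2e^{-cr}.\label{weighted}
\end{align}
For \eqref{hardy}, the hypothesis follows from the last bound in \eqref{green}. For \eqref{weighted}, note that if $y\in\mathcal S_k(x)$ and $\|z-x\|_\infty\le2^{k+1}$, then $\jp{y-x}^{-\alpha}H(y-z)\le C\jp{y-z}^{-(\alpha+d-4)}$.

The constant $\kappa$ enters the proofs only through the next lemma. It is an averaged, finite time form of the hitting estimates of \cite{Zhu}. Let $\pi_h(y):=\bP(y\in\cR_h)$, so that $\pi_h\le G_h$.

\begin{lemma}\label{lem.hit}
There is $\kappa\in(0,1]$ such that $\|\pi_h-\kappa G_h\|_1=o(h)$.
\end{lemma}
\begin{proof}
By symmetry $\pi_h(y)=\bP_y(0\in\cR_h)$, so $\pi_{h+1}=1-\Phi(1-P\pi_h)$ away from the origin. Thus $e_h:=\pi_{h+1}-P\pi_h$ satisfies $|e_h|\le CG^2$, which is summable. As $\pi_h$ increases with $h$, the functions $e_h$ converge in $\ell^1$ to some $e$. Put $\kappa:=\sum_ye(y)$. From $\pi_h=\sum_{k<h}P^ke_{h-1-k}$ we get $\|\pi_h-G_h*e\|_1=o(h)$. Also $\|G_h*e-\kappa G_h\|_1=o(h)$, by \eqref{smooth} and dominated convergence. Hence $\bE|\cR_h|/h\to\kappa$, and $\kappa\le1$.

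Sorting pairs of vertices by their last common ancestor gives $\bE[\ell_h^2]\le2G(0)G_h+\sigma^2G_h*G^2$. By Cauchy--Schwarz, $h^2\le\bE|\cR_h|\cdot\sum_y\bE[\ell_h(y)^2]\le Ch\,\bE|\cR_h|$. So $\kappa>0$.
\end{proof}

We now extend $\cE$ to the set $\cM$ of positive measures $m$ on $\R^d$ with $\int\jp x^{-4}dm<\infty$, by
\begin{equation}\label{dual}
\cE(m):=\sup_{u\in C_c^\infty}\int\mathcal Lu\,dm,\qquad\mathcal Lu:=-\frac1{2d}\Delta u-\frac{\sigma^2}2u^2.
\end{equation}
Fix $\chi\in C_c^\infty$ with values in $[0,1]$ and equal to $1$ on the unit ball, and let $\chi_R:=\chi(\cdot/R)$. For a smooth positive density, \eqref{dual} agrees with \eqref{def.E}. One inequality follows by integrating by parts and maximizing pointwise, and the other by taking $u=-\chi_R\Delta\rho/(2d\sigma^2\rho)$. By \eqref{dual}, $\cE$ is subadditive, and does not increase under convolution with a probability density.

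Let $\phi$ be the probability density proportional to $\exp(-\sqrt{1+\|x\|^2})$, and $\phi_r:=r^{-d}\phi(\cdot/r)$. We call $\rho$ \emph{regular} if $\rho=\nu*\phi_r$, with $r>0$ and $\nu$ a nonzero finite measure of compact support. For an integer $s$, we let $\Pi_sm$ be the step function equal to $s^dm(B)$ on each $B=(z+[0,1)^d)/s$, $z\in\Z^d$.

\begin{lemma}\label{lem.energy}
Let $m\in\cM$ be nonzero with $\cE(m)<\infty$. Then $m$ has a density $\rho$. There are regular $\rho_n$ converging to $\rho$ in $L^1_{\rm loc}$, with $\int\rho_n\le\int\rho$ and $\limsup\cE(\rho_n)\le\cE(\rho)$. Moreover, for all $s\ge1$ and $z\in\Z^d$,
\begin{equation}\label{sobolev}
\|\rho\|_{\frac d{d-4}}\le C\cE(\rho),\qquad\int_{z+[0,1)^d}|\rho-\Pi_s\rho|\le\frac Cs\,\cE(\rho).
\end{equation}
\end{lemma}
\begin{proof}
Call $\rho$ \emph{tame} if it is smooth and positive, and each of its partial derivatives is bounded by a multiple of $\rho$. Let $\rho=e^w$ be tame and integrable, and set $W:=\Delta\rho/\rho=\Delta w+|\nabla w|^2$. Integration by parts and the identity $\nabla w\cdot\nabla\Delta w=\frac12\Delta|\nabla w|^2-|D^2w|^2$ give
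$$\int\rho W^2=-\int\rho\,\nabla W\cdot\nabla w=\int\rho|D^2w|^2+\frac12\int\rho W|\nabla w|^2.$$
Let $X$ and $Y$ be the norms of $|\nabla w|^2$ and $W$ in $L^2(\rho)$. Since $|\nabla w|^2\le|W|+\sqrt d\,|D^2w|$, we get $X\le Y+\sqrt{d(Y^2+XY/2)}$. Hence $X\le CY$, that is
\begin{equation}\label{bochner}
\int\frac{|\nabla\rho|^4}{\rho^3}\le C\cE(\rho).
\end{equation}
Sobolev's inequality for $\rho^{1/4}\in W^{1,4}(\R^d)$ gives the first bound in \eqref{sobolev}. H\"older's inequality then bounds the integral of $|\nabla\rho|$ over a unit cube by $C\cE(\rho)$, and Poincar\'e's inequality gives the second bound.

We now approximate a general $m$ in the vague topology, in four steps, none of which increases the mass. First replace $m$ by $\rho:=m*\phi_r$, with $r$ small. This function is tame, belongs to $\cM$, and has no larger energy.

Second, let $\rho_R:=\rho e^\zeta$ with $\zeta(x):=1-\sqrt{1+\|x/R\|^2}$. It is tame and integrable, and $\eps_R:=R^{-4}\int\rho_R\to0$ by dominated convergence, since $\rho\in\cM$. We have
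$$\frac{\Delta\rho_R}{\rho_R}=\frac{\Delta\rho}\rho+2\nabla\log\rho_R\cdot\nabla\zeta-|\nabla\zeta|^2+\Delta\zeta,\qquad|\nabla\zeta|\le\frac1R,\quad|\Delta\zeta|\le\frac d{R^2}.$$
Taking norms in $L^2(\rho_R)$, and applying \eqref{bochner} to $\rho_R$, we obtain
$$\cE(\rho_R)^{1/2}\le\cE(\rho)^{1/2}+C\eps_R^{1/4}\cE(\rho_R)^{1/4}+C\eps_R^{1/2}.$$
As $\cE(\rho_R)$ is finite, $\limsup_R\cE(\rho_R)\le\cE(\rho)$.

Third, if $\rho$ is tame and integrable, then $|\Delta(\rho\chi_R^4)-\chi_R^4\Delta\rho|\le C(\rho)\,\chi_R^2\rho/R$. Pointwise maximization in \eqref{dual} gives $\limsup_R\cE(\rho\chi_R^4)\le\cE(\rho)$. Fourth, convolve again with $\phi_r$.

A diagonal argument yields regular $\rho_n\to m$ with the required mass and energy. They are bounded in $W^{1,1}_{\rm loc}$ by the first paragraph. So they converge in $L^1_{\rm loc}$, and \eqref{sobolev} passes to the limit.
\end{proof}

\section{Plan of the proof}\label{sec.plan}
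We work at an integer scale $N$, which will be close to $n^{1/d}$ or $t^{1/d}$. A \emph{cube} is one of the sets $Q_z:=(Nz+[0,N)^d)\cap\Z^d$, $z\in\Z^d$. The first step controls the intersection around every point and at all scales.

\begin{proposition}\label{prop.scales}
For every $A>0$ there is $M$ such that, for $1\le j\le\frac d{d-4}$ and $N$ large,
$$\bP\big(U_{d-j(d-4)}(\cX_j)>MN^{j(d-4)}\big)\le e^{-AN^{d-4}}.$$
\end{proposition}
The second step discards the dilute part and bounds the number of remaining cubes.
\begin{proposition}\label{prop.cubes}
Assume $p>\frac d{d-4}$. For all $\eta,A>0$ there is $k$ such that, for $N$ large, with probability at least $1-e^{-AN^{d-4}}$, all but $\eta N^d$ points of $\cX_p$ can be covered by $k$ cubes.
\end{proposition}

The third step replaces the range by a function of the local times. When $s$ divides $N$, we split each cube into $s^d$ \emph{cells} of side $N/s$.

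\begin{proposition}\label{prop.replace}
For all $\eta,A>0$ there are $s_0$ and $\delta>0$ with the following properties.

(i) Let $s\ge s_0$, and let $N$ be a large enough multiple of $s$. For every cube $Q$ and every $\Lambda\subseteq Q$, with probability at least $1-e^{-AN^{d-4}}$,
$$\sum_{\text{cells }B\subseteq Q}\Big|\,|\cR\cap\Lambda\cap B|-\big(1-e^{-\kappa\ell(B)/|B|}\big)|\Lambda\cap B|\,\Big|\le\eta N^d.$$

(ii) Let $N$ be large enough. For every $\Lambda\subseteq\Z^d$ the following holds with probability at least $1-e^{-AN^{d-4}}$. If $|\cT|\le N^d$, then $|\cR\cap\Lambda|\le\kappa\ell(\Lambda)+\eta N^d$. If in addition $\ell(\Lambda\cap Q)\le\delta N^d$ for all cubes $Q$, then $|\cR\cap\Lambda|\ge\kappa\ell(\Lambda)-\eta N^d$.
\end{proposition}

For $x\in\R^d$, let $\bar\rho(x):=\ell(B)/|B|$, where $B$ is the cell containing $\lfloor Nx\rfloor$. Quantities attached to the $i$-th walk carry a superscript $i$. For $Z\subset\Z^d$, let $\widehat Z:=Z+[0,1)^d$. Apply (i) to each walk $i\le p$ in turn, conditionally on the previous ones, with $\Lambda=\cX_{i-1}\cap Q$, where $\cX_0:=\Z^d$. We find that for all $k,\eta,A$, if $s$ and then $N$ are large, and $|Z|\le k$,
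\begin{equation}\label{replace.p}
\bP\Big(\sum_{z\in Z}\Big|\frac{|\cX_p\cap Q_z|}{N^d}-\int_{z+[0,1)^d}\prod_{i=1}^p(1-e^{-\kappa\bar\rho^i})\Big|>\eta\Big)\le e^{-AN^{d-4}}.
\end{equation}

It remains to estimate the deviations of $\bar\rho$, in a way that can be summed over the positions of the cubes. For a finite nonempty $Z\subset\Z^d$, let $\cH_Z$ be the event that each of the $p$ walks visits each $Q_z$, $z\in Z$. Set
$$T(Z):=\sum_{\mathfrak t}\prod_{\{z,z'\}\in\mathfrak t}H(z-z'),\qquad\tau(Z):=T(Z)\sum_{z\in Z}H(z),$$
where $\mathfrak t$ runs over the trees with vertex set $Z$. Note that $\tau(Z)\le C(k)$ if $|Z|\le k$. When $q>\frac d{d-4}$ the function $H^q$ is summable, and summing over one leaf at a time gives
\begin{equation}\label{summable}
\sum_{1\le|Z|\le k}\tau(Z)^q<\infty.
\end{equation}

Fix $s$, and let $N\to\infty$ along some multiples of $s$. A sequence of sets $Z=Z(N)$ is \emph{clustered} if $Z=\bigcup_{j\le J}(x_j+D_j)$, where $J$ and the finite sets $D_j$ do not depend on $N$, and the mutual distances of the points $x_j=x_j(N)\in\Z^d$ tend to infinity. Every sequence of nonempty sets of bounded cardinality has a clustered subsequence. This is an elementary form of the compactification of \cite{MV}.

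The \emph{profile} of the walks is the family of restrictions of $\bar\rho^i(x_j+\cdot)$ to $\widehat D_j$, for $i\le p$ and $j\le J$. It belongs to a fixed finite dimensional space. The profile of a family of measures $(m^i_j)$ is the family of restrictions of $\Pi_sm_j^i$ to $\widehat D_j$.

\begin{proposition}\label{prop.upper}
Let $p\ge1$ and $0\le q<p$. For every clustered sequence and every closed set $F$ of profiles,
$$\limsup_{N\to\infty}\frac1{N^{d-4}}\log\frac{\bP(\cH_Z,\ \text{the profile is in }F)}{\tau(Z)^q}\le-\inf\sum_{i,j}\cE(m^i_j),$$
the infimum being over families in $\cM$ with profile in $F$. If $p=1$ and the event $\{|\cT|\le N^d\}$ is added on the left, the infimum may be restricted to families of total mass at most $1$.
\end{proposition}

\begin{proposition}\label{prop.lower}
Let $\rho$ be regular, $D\subset\Z^d$ finite, $s\ge1$ and $\eta>0$. Let $n,N\to\infty$, with $s$ dividing $N$, and with $n/N^d$ tending to a finite limit larger than $\int\rho$. Then
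$$\liminf\frac1{N^{d-4}}\log\bP\big(|\cT|=n,\ \bar\rho\ge\Pi_s\rho-\eta\text{ on }\widehat D\big)\ge-\cE(\rho).$$
\end{proposition}

\section{Proof of Propositions \ref{prop.scales} and \ref{prop.cubes}}\label{sec.cubes}
\subsection{Proof of Proposition \ref{prop.scales}}
Let $\alpha_j:=d-j(d-4)$ and $R:=\lceil\exp(2AN^{d-4})\rceil$. Note that $\alpha_1=4$, and that at most five walks are involved. Outside an event of probability $C/R$ their ranges lie in $[-R,R]^d$. The supremum defining $U_{\alpha_j}(\cX_j)$ is then attained in this box.

For each $x$ in the box, apply \eqref{hardy} to the first walk with $r=KN^{d-4}$. For $2\le j\le\frac d{d-4}$, apply \eqref{weighted} to the $j$-th walk, given the previous ones, with the same $r$, with $\Lambda=\cX_{j-1}$ and $\alpha=\alpha_j\ge0$. Outside a further event of probability $CR^d\exp(-cKN^{d-4})$, we obtain
$$U_4(\cX_1)\le KN^{d-4},\qquad U_{\alpha_j}(\cX_j)\le KN^{d-4}\,U_{\alpha_{j-1}}(\cX_{j-1}).$$
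It suffices to take $K$ large in terms of $A$, and $M=K^5$.\qed

\subsection{A tree-graph bound under exponential tilting}
For $f=0$ the next lemma is a weak form of the moment bounds of \cite{AS24}, which refine the tree-graph inequality of \cite{AN}. The general case is needed in Section \ref{sec.ldp}.

\begin{lemma}\label{lem.tree}
Fix $\theta\in(0,1)$ and $k,L\ge1$. Let $f:\Z^d\to\R$ vanish outside a union of $k$ balls of radius $LN$, with $\|f\|_\infty$ below a small constant depending on $\mu$. Set $V:=f-\log\Phi(Pe^f)$. There is $C=C(\theta,k,L)$ such that for $N\ge2$ and $1\le|Z|\le k$,
$$\bE\big[e^{\theta\ell(V)};\ \cR\cap Q_z\ne\varnothing\ \ \forall z\in Z\big]\le N^C\tau(Z).$$
\end{lemma}
\begin{proof}
For $Y\subset\Z^d$, let $w_Y(x):=\bE_x[e^{\theta\ell(V)};Y\subseteq\cR]$, and let $w:=w_\varnothing$. By Lemma \ref{lem.super}, $\bE_xe^{\ell(V)}\le e^{f(x)}$. Hence $\mu(0)e^{\theta V}\le w\le e^{\theta f}$. Set
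$$a:=e^{\theta V}\Phi'(Pw),\qquad\Gamma:=\sum_{n\ge0}(aP)^n.$$
The function $a$ is bounded, and $a\le1$ outside the union of $k$ balls $K_1,\dots,K_k$ of radius $LN+1$.

We first show that
\begin{equation}\label{tilted.green}
\Gamma(x,y)\le N^CG(x-y).
\end{equation}
Conditioning on the first generation shows, by induction on $n$, that generation $n$ contributes $(aP)^n(x,y)w(y)$ to $\bE_x[e^{\theta\ell(V)}\ell(y)]$. So this expectation equals $\Gamma(x,y)w(y)$. By Lemma \ref{lem.shell}, each moment of $\ell(y)$ is bounded uniformly in $x$ and $y$. H\"older's inequality now gives $\Gamma\le C$.

Let $a_j$ equal $a$ on $K_1\cup\dots\cup K_j$ and $\min(a,1)$ elsewhere, and let $\Gamma_j:=\sum_n(a_jP)^n$. Then $\Gamma_0(x,y)\le G(x-y)$ and $\Gamma_j\le\Gamma_k=\Gamma$. With $E:=(a_j-a_{j-1})P$, a decomposition at the first and last factors $E$ gives
$$\Gamma_j=\Gamma_{j-1}+\Gamma_{j-1}(E+E\Gamma_jE)\Gamma_{j-1}.$$
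The kernel $E+E\Gamma_jE$ is bounded, and is supported on pairs $(b,b')$ within distance one of $K_j$. For such pairs, $G(x-b)G(b'-y)\le CN^{d-2}G(x-y)$. So \eqref{tilted.green} follows by induction on $j$.

Next we show, by induction on $|Y|\le k$, that for $Y\neq\varnothing$,
\begin{equation}\label{wY}
w_Y(x)\le N^C\,T(Y)\sum_{y\in Y}G(x-y).
\end{equation}
If $x\in Y$, then $w_Y(x)=w_{Y\setminus\{x\}}(x)$. If $x\notin Y$ and $Y\subseteq\cR$, there is a partition $\mathcal P$ of $Y$ whose blocks are covered by the subtrees of distinct children of the root. Thus $w_Y\le e^{\theta V}\sum_{\mathcal P}\Phi^{(|\mathcal P|)}(Pw)\prod_{B\in\mathcal P}Pw_B$ off $Y$. Altogether,
$$w_Y\le aPw_Y+\Sigma,\qquad\Sigma:=\sum_{y\in Y}w_{Y\setminus\{y\}}(y)\1_{\{y\}}+C\sum_{|\mathcal P|\ge2}\prod_{B\in\mathcal P}Pw_B.$$
This remains true if the two occurrences of $w_Y$ are restricted to trees of height less than $h+1$ and $h$ respectively. Iterating from $h=0$ gives $w_Y\le\Gamma\Sigma\le N^CG*\Sigma$.

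The first sum in $\Sigma$ gives a term of the form \eqref{wY}, by the induction hypothesis and $G\le CH$ (or by $w\le C$ if $|Y|=1$). For the second sum we use that, for $2\le r\le k$,
$$\sum_zG(x-z)\prod_{j=1}^rG(z-y_j)\le C\Big(\sum_{j=1}^rG(x-y_j)\Big)\sum_{i=1}^r\prod_{j\ne i}H(y_i-y_j).$$
To see this, let $y_i$ be the point closest to $z$. Bound $G(z-y_j)$ by $CH(y_i-y_j)$ for all but one of the $j\ne i$, and apply \eqref{three}. Spanning trees of the blocks, joined by a star, form a spanning tree of $Y$. This proves \eqref{wY}.

Finally take $x=0$, and sum \eqref{wY} over the choices of one point $y_z$ in each $Q_z$. Since $H(y_z-y_{z'})\le CH(z-z')$ and $G(y_z)\le CH(z)$, the lemma follows.
\end{proof}

Taking $f=0$ gives $\bP(\cH_Z)\le N^C\tau(Z)^p$. So for any event $E$, any $0\le q<p$ and $1\le|Z|\le k$,
\begin{equation}\label{holder}
\bP(E\cap\cH_Z)\le N^C\,\bP(E)^{1-q/p}\,\tau(Z)^q.
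\end{equation}

\subsection{Proof of Proposition \ref{prop.cubes}}
Call a cube $Q$ \emph{dense} if $\ell^1(Q)>\delta N^d$, with $\delta$ to be chosen. Let $j:=\lfloor\frac d{d-4}\rfloor$. Then $j\le p-1$ and $0\le\alpha_j\le d-5$. Let $\Lambda$ be the set of points of $\cX_j$ which are not in a dense cube.

Assume $U_{\alpha_j}(\cX_j)\le MN^{d-\alpha_j}$, with $M$ given by Proposition \ref{prop.scales} for $2A$. Let $R\ge1$. A ball of radius $RN$ contains at most $C\delta R^dN^d$ points of $\Lambda$. Using \eqref{green} inside this ball, we get
$$U_{d-4}(\Lambda)\le C\delta^{4/d}R^4N^4+(RN)^{\alpha_j-(d-4)}MN^{d-\alpha_j}\le\Big(C\delta^{4/d}R^4+\frac MR\Big)N^4.$$
Take $R$ large and then $\delta$ small. Now apply \eqref{weighted} with $\alpha=0$ to the $p$-th walk. It gives $|\Lambda\cap\cR^p|\le\eta N^d$, outside an event of probability $2e^{-2AN^{d-4}}$.

The other points of $\cX_p$ lie in dense cubes visited by all the walks. By \eqref{weighted} and \eqref{green}, $k$ given cubes are all dense with probability at most $2\exp(-c\delta k^{1-4/d}N^{d-4})$. Fix $q\in(\frac d{d-4},p)$. By \eqref{holder} and \eqref{summable}, the probability that some $k$ dense cubes are visited by all the walks is at most
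$$N^{C(k)}\exp\big(-c(1-q/p)\delta k^{1-4/d}N^{d-4}\big).$$
We conclude by taking $k$ large.\qed

\section{Proof of Proposition \ref{prop.replace}}
\subsection{Cutting the tree into slices}
We may assume $\eta\le1$, and it suffices to prove the result with $C\eta$ in place of $\eta$. Let $h:=\lfloor\eps N^2\rfloor$, with $\eps$ small, and fix an offset $a\in\{0,\dots,h-1\}$. List in breadth-first order the vertices $v_1,\dots,v_I$ whose generation is equal to $a$ modulo $h$, and let $X_i:=S_{v_i}$. The $i$-th \emph{piece} consists of $v_i$ and its descendants at distance less than $h$. Let $\ell^{(i)}$ be its local times, and let $\mathcal U_i$ be the set of sites visited by the first $i$ pieces. The pieces partition the tree, apart from its first $a$ generations.

Let $\cF_i$ be generated by generations $0,\dots,a$, by the first $i$ pieces, and by the children of their vertices, all with their positions. Then $\{i\le I\}$ and $X_i$ are $\cF_{i-1}$-measurable. Given $\cF_{i-1}$, the $i$-th piece has the law of the first $h$ generations under $\bP_{X_i}$. Terms with $i>I$ are taken to be zero. Set
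$$\hat\ell:=\sum_{i\le I}G_h(\cdot-X_i).$$

With $\lambda_0:=c/h^2$ and $c$ small, one has for all $x$ and $\Lambda\subseteq\Z^d$,
\begin{equation}\label{piece}
\bE_x[e^{\lambda_0\ell_h(\Lambda)}]-1\le6\lambda_0\,G_h(\Lambda-x).
\end{equation}
Indeed, by \eqref{taylor}, $f_k(x):=\bE_x[e^{\lambda_0\ell_k(\Lambda)}]-1$ satisfies $f_{k+1}\le2\lambda_0\1_\Lambda+(1+C_1\|f_k\|_\infty)Pf_k$. If $6C_1c\le1$, induction gives $f_k\le2\lambda_0(1+1/h)^k\,G_k*\1_\Lambda\le6\lambda_0h$ for $k\le h$. In particular the first generations are harmless:
\begin{equation}\label{top}
\bP(\ell_h(\Z^d)>\eta N^d)\le2\exp(-c\eta\eps^{-2}N^{d-4}).
\end{equation}

\begin{lemma}\label{lem.mart}
Let $B$ run over $r$ disjoint subsets of $\Z^d$, with union $K$. Let $Y_i^B$ be $\cF_i$-measurable with $|Y^B_i|\le\ell^{(i)}(B)$, and set $\sM^B_j:=\sum_{i\le j}(Y_i^B-\bE[Y_i^B\mid\cF_{i-1}])$. For integers $1\le x\le y$,
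$$\bP\Big(\sum_B\max_j|\sM_j^B|\ge x+r,\ \hat\ell(K)\le y\Big)\le(2x+2)^r\exp\Big(-\frac{cx^2}{yh^2}\Big).$$
\end{lemma}
\begin{proof}
On this event there are signs $\sigma_B$ and integers $x_B\ge0$ with sum $x$, such that each $\sigma_B\sM^B$ enters $[x_B,\infty)$. There are at most $(2x+2)^r$ choices. Fix one, let $\zeta_B$ be the entrance times, and set $Y_i:=\sum_B\sigma_BY_i^B\1\{i\le\zeta_B\}$. Then $|Y_i|\le\ell^{(i)}(K)$, and on the event for this choice the compensated sum $\sM$ of the $Y_i$ has final value at least $x$.

For $0\le\lambda\le\lambda_0$ one has $e^{\lambda Y}-1-\lambda Y\le(\lambda/\lambda_0)^2(e^{\lambda_0|Y|}-1)$. So by \eqref{piece},
$$\exp\Big(\lambda\sM_j-\frac{6\lambda^2}{\lambda_0}\sum_{i\le j}G_h(K-X_i)\Big)$$
is a supermartingale. Take $\lambda=\lambda_0x/(12y)$.
\end{proof}

\subsection{Proof of (i)}
Fix $x_0\in Q$ and let $\omega(x):=\jp{(x-x_0)/N}^{-4}$. By \eqref{hardy} there is $M=M(A)\ge1$ such that $\ell(\omega)\le MN^d$ outside an event of probability $e^{-2AN^{d-4}}$. In that case some offset satisfies
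\begin{equation}\label{offset}
\sum_{i\le I}\omega(X_i)\le MN^d/h.
\end{equation}
At the price of a factor $h$ in the probability, we fix the offset and work on \eqref{offset}.

For a cell $B\subseteq Q$, let $g_B(x):=G_h(B-x)/|B|$, and set
$$e(x):=\sum_{B\subseteq Q}\sum_{y\in B}|\pi_h(y-x)-\kappa g_B(x)|.$$
We claim that if $s\ge\eps^{-3}$ and $N$ is large, then for all $x$,
\begin{equation}\label{errors}
G_h(Q-x)\le Ch\,\omega(x),\qquad e(x)\le C\eps^2h\,\omega(x).
\end{equation}
If $\|x-x_0\|\ge2\sqrt dN$, then \eqref{smooth} gives $e(x)\le2G_h(Q-x)\le C\eps^2h\,\omega(x)$. Otherwise $\omega(x)\ge c$ and $G_h(Q-x)\le h$. Moreover, by \eqref{smooth} and Lemma \ref{lem.hit},
$$e(x)\le\|\pi_h-\kappa G_h\|_1+C\frac Ns\sqrt h\le C\eps^2h.$$
This proves \eqref{errors}. It follows that $\hat\ell(Q)\le CMN^d$ and $\sum_ie(X_i)\le CM\eps^2N^d$.

Let $u_i^B:=|(\Lambda\cap B)\setminus\mathcal U_i|$ be the number of sites still vacant. Let $\sM^B$ and $\widetilde\sM^B$ be the martingales of Lemma \ref{lem.mart} for $Y_i^B=u^B_{i-1}-u_i^B$ and $Y_i^B=\ell^{(i)}(B)$ respectively. Outside an event of probability $N^{C(s)}\exp(-c\eta^2N^{d-4}/(M\eps^2))$,
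\begin{equation}\label{mart.small}
\sum_B\max_j|\sM^B_j|+\sum_B\max_j|\widetilde\sM_j^B|\le\eta N^d.
\end{equation}
The conditional mean of $u^B_{i-1}-u^B_i$ is the sum of $\pi_h(\cdot-X_i)$ over the vacant sites. Therefore
$$u_i^B=\big(1-\kappa g_B(X_i)\big)u^B_{i-1}-(\sM_i^B-\sM^B_{i-1})+e_i^B,\qquad\sum_B|e_i^B|\le e(X_i).$$
Here $g_B\le h/|B|\to0$. So the products $\beta_i^B:=\prod_{i<j\le I}(1-\kappa g_B(X_j))$ lie in $[0,1]$ and increase with $i$. Solving the recursion and summing by parts gives
$$\big|u_I^B-\beta_0^B\,|\Lambda\cap B|\big|\le2\max_j|\sM^B_j|+\sum_i|e_i^B|.$$
Furthermore,
$$\big|\beta_0^B-e^{-\kappa\hat\ell(B)/|B|}\big|\le\sum_ig_B(X_i)^2\le\frac{h\,\hat\ell(B)}{|B|^2},\qquad|\ell(B)-\hat\ell(B)|\le\ell_h(B)+|\widetilde\sM^B_I|,$$
and $|(\Lambda\cap B)\setminus\cR|$ differs from $u_I^B$ by at most $\ell_h(B)$. So when \eqref{mart.small} holds, the sum in (i) is at most
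$$2\eta N^d+CM\eps^2N^d+\frac h{|B|}\,CMN^d+2\ell_h(\Z^d).$$
The third term is $o(N^d)$, and the last one is controlled by \eqref{top}. We conclude by choosing $\eps$ small in terms of $\eta$ and $A$, and $s_0:=\eps^{-3}$.\qed

\subsection{Proof of (ii)}
If $|\cT|\le N^d$, some offset has $I\le N^d/h$, and hence $\hat\ell(\Z^d)\le N^d$. Again we fix the offset. Let
$$Y_i:=|\Lambda\cap(\mathcal U_i\setminus\mathcal U_{i-1})|-\kappa\ell^{(i)}(\Lambda).$$
Then $|Y_i|\le\ell^{(i)}(\Lambda)$, and $\sum_iY_i$ differs from $|\cR\cap\Lambda|-\kappa\ell(\Lambda)$ by at most $\ell_h(\Z^d)$. For $\eps$ small, \eqref{top} and Lemma \ref{lem.mart} allow us to replace the latter quantity by $\sum_i\bE[Y_i\mid\cF_{i-1}]$. The error is at most $2\eta N^d$, outside an event of probability $e^{-2AN^{d-4}}$. By Lemma \ref{lem.hit}, uniformly in $i$ and $\Lambda$,
$$\bE[Y_i\mid\cF_{i-1}]=-\pi_h\big((\Lambda\cap\mathcal U_{i-1})-X_i\big)+o(h).$$
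This gives the first assertion. Under the additional hypothesis, a ball of radius $N$ contains at most $C\delta N^d$ points of $\Lambda\cap\cR$. By \eqref{green} and \eqref{smooth}, for all $x$,
$$G_h\big((\Lambda\cap\cR)-x\big)\le C\delta^{2/d}N^2+Ch^3N^{-4}\le C\big(\delta^{2/d}\eps^{-1}+\eps^2\big)h.$$
This is at most $\eta h$ if $\eps$ and then $\delta$ are small. The second assertion follows, since $\pi_h\le G_h$.\qed

\section{Proof of Propositions \ref{prop.upper} and \ref{prop.lower}}\label{sec.ldp}
\subsection{Proof of Proposition \ref{prop.upper}}
Let $\alpha$ be a real number smaller than the infimum. Choose $r_N\to\infty$ so that the balls of radius $r_N$ around the $x_j$ are disjoint, and set
$$\mathfrak m^i_j:=N^{-d}\sum_{y:\ \|y/N-x_j\|<r_N}\ell^i(y)\,\delta_{y/N-x_j}.$$
For large $N$ this family has the same profile as the walks. If $p=1$ and $|\cT|\le N^d$, its total mass is at most $1$.

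The set $\cM_M:=\{m:\int\jp x^{-4}dm\le M\}$ is compact for the vague topology. By \eqref{hardy}, $\bP(\mathfrak m^i_j\notin\cM_M)\le2\exp(-cMN^{d-4})$. Taking $M$ large and using \eqref{holder}, we may restrict to the event that all $\mathfrak m^i_j$ belong to $\cM_M$.

Let $\mathcal K$ be the set of families in $\cM_M$ with profile in $F$, and with the mass constraint if it is imposed. Consider a family of finite energy in the closure of $\mathcal K$. Its members have densities by Lemma \ref{lem.energy}, so the profile map is continuous at this family. The mass constraint is closed. So the family belongs to $\mathcal K$. Thus the total energy exceeds $\alpha$ on the whole closure. By \eqref{dual} and compactness, $\mathcal K$ is covered by finitely many sets
$$\Big\{(m^i_j):\ \sum_{i,j}\int\mathcal Lu^i_j\,dm^i_j>\alpha\Big\},\qquad u^i_j\in C_c^\infty.$$

Fix one of them. Put $f^i(y):=N^{-2}\sum_ju^i_j(y/N-x_j)$ and $V^i:=f^i-\log\Phi(Pe^{f^i})$. The summands have disjoint supports for large $N$, and $\log\Phi(e^\lambda)=\lambda+\sigma^2\lambda^2/2+O(\lambda^3)$. A Taylor expansion gives
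$$V^i(y)=N^{-4}\sum_j\mathcal Lu^i_j(y/N-x_j)+O(N^{-6}).$$
The error vanishes beyond distance $CN$ of the points $Nx_j$, and the time spent within that distance is at most $CMN^d$. So on the event considered, $\sum_i\ell^i(V^i)\ge(\alpha-o(1))N^{d-4}$. By Markov's inequality, independence and Lemma \ref{lem.tree}, its intersection with $\cH_Z$ has probability at most
$$\exp\big(-\theta(\alpha-o(1))N^{d-4}\big)\,N^C\tau(Z)^p.$$
Since $\tau(Z)^p\le C\tau(Z)^q$, we conclude by letting $\theta\to1$.\qed

\subsection{Proof of Proposition \ref{prop.lower}}
Write $\psi_N:=\psi(\cdot/N)$ for a function $\psi$ on $\R^d$, and let $W:=\Delta\rho/\rho$. As $\rho$ is regular, it is tame, and $W$ is smooth and bounded. Since $\Delta\phi/\phi\to1$ at infinity, we also have $W\ge c>0$ outside a ball. Uniformly on $\Z^d$,
$$a:=\frac{\rho_N}{P\rho_N}=1-\frac{W_N}{2dN^2}+O(N^{-4}).$$
Let $\mu_y(k):=\mu(k)e^{\lambda(y)k}/\Phi(e^{\lambda(y)})$ be the tilt of $\mu$ with mean $a(y)$. Then $\lambda=O(N^{-2})$, and the relative entropy of $\mu_y$ with respect to $\mu$ is
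\begin{equation}\label{entropy}
\frac{(a(y)-1)^2}{2\sigma^2}+O(N^{-6})=\frac{W_N(y)^2}{8d^2\sigma^2N^4}+O(N^{-6}).
\end{equation}

Explore the tree one vertex at a time in breadth-first order, revealing the children of each vertex and their positions. Stop after $n_0:=\lfloor N^d\int\rho\rfloor$ steps, or when the tree is exhausted. Under $\bQ$, an explored vertex at $y$ has offspring law $\mu_y$. Let $\ell^\circ$ count the positions of the explored vertices, and $\mathcal A$ those of their unexplored children. For bounded $\psi$,
$$\sM(\psi):=\mathcal A(\psi_N)-\psi(0)-\ell^\circ(aP\psi_N-\psi_N)$$
is a sum of $n_0$ martingale differences under $\bQ$, with bounded moments of all orders. By Burkholder's inequality, $\bE_\bQ|\sM(\psi)|^r\le C(r,\psi)N^{dr/2}$ for all $r\ge2$.

Let $\Omega:=\{|\cT|>n_0\}=\{\mathcal A\ne0\}$. By the choice of $a$, we have $\mathcal A(\rho_N)=\rho(0)+\sM(\rho)$. So Cauchy--Schwarz gives $\bQ(\Omega)\ge cN^{-d}$. Since $d/2<d-2$, the moment bounds show that $N^{2-d}\sM(\psi)\to0$ in probability under $\bQ(\cdot\mid\Omega)$. The limits below are all taken in this sense. Set
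$$\mathfrak m:=N^{-d}\sum_y\ell^\circ(y)\delta_{y/N},\qquad\mathfrak a:=N^{2-d}\sum_y\mathcal A(y)\delta_{y/N}.$$
For $\psi$ smooth and bounded, with bounded derivatives, we have obtained
\begin{equation}\label{stationary}
\mathfrak a(\psi)-\frac1{2d}\,\mathfrak m(\Delta\psi-W\psi)\longrightarrow0.
\end{equation}
Taking $\psi=\rho$ shows that $\mathfrak a$ tends to zero on compact sets. Taking $\psi=1-\chi_R$, with $R$ large, gives $\mathfrak a(\psi)+c\,\mathfrak m(\psi)\le CR^{-2}+o(1)$. Hence $\mathfrak a(\R^d)\to0$, and the random measures $\mathfrak m$ are tight.

By \eqref{stationary}, any limit in law $g$ of $\mathfrak m$ almost surely solves $\Delta g=Wg$ in the sense of distributions, and has mass $\int\rho$. It is smooth by elliptic regularity, and positive by Harnack's inequality. The ratio $v:=\rho/g$ solves ${\rm div}(g^2\nabla v)=0$. Testing against $v\chi_R^2$ gives
$$\int\chi_R^2\,g^2|\nabla v|^2\le4\int\rho^2|\nabla\chi_R|^2,$$
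which vanishes as $R\to\infty$. So $v$ is constant and $g=\rho$. Thus $\mathfrak m\to\rho$ weakly, in probability.

The logarithm of $d\bQ/d\bP$ is the sum of \eqref{entropy} over the explored vertices, plus a martingale. The increments of this martingale are $O(N^{-2})$ in every $L^r$, so it is $o(N^{d-4})$ by the argument above. Therefore $N^{4-d}\log(d\bQ/d\bP)\to\cE(\rho)$. It follows that for every $\eps>0$, the event
$$\Omega\cap\{\mathfrak a(\R^d)\le\eps\}\cap\{\Pi_s\mathfrak m\ge\Pi_s\rho-\eta\text{ on }\widehat D\}$$
has $\bP$-probability at least $\exp(-(\cE(\rho)+\eps)N^{d-4})$ for large $N$.

On this event there are $z\in[1,\eps N^{d-2}]$ unexplored children. We require their subtrees to have $j:=n-n_0\ge cN^d$ vertices in total. Both $n-1$ and $n_0+z-1$ are multiples of the span of $\mu$, hence so is $j-z$. By \eqref{forest}, this requirement has conditional probability at least $cj^{-3/2}\exp(-C\eps^2N^{d-4})$. Since $\bar\rho\ge\Pi_s\mathfrak m$, we conclude by letting $\eps\to0$.\qed

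\section{Proof of Theorems \ref{theo.range}--\ref{theo.crit}}\label{sec.theo}
Put $\gamma:=1-\frac4d$. The dilation $\rho\mapsto\rho(\cdot/\lambda)$ multiplies $\cE$ by $\lambda^{d-4}$, and integrals of functions of $\rho$ by $\lambda^d$.

\subsection{Proof of Theorems \ref{theo.inter}, \ref{theo.box} and \ref{theo.crit}}
Let $p\ge\frac d{d-4}$, and define $\cJ_p$ as in Theorem \ref{theo.inter}. It is finite, as one sees by dilating $\phi$. It is positive by \eqref{sobolev}, since $(1-e^{-\kappa\rho})^p\le\rho^{d/(d-4)}$. By dilation, $p\,\cE(\rho)\ge\cJ_p\big(\int(1-e^{-\kappa\rho})^p\big)^\gamma$ for regular $\rho$. Lemma \ref{lem.energy} extends this to all elements of $\cM$ of finite energy. The inequality of arithmetic and geometric means and H\"older's inequality then give
\begin{equation}\label{variational}
\sum_{i=1}^p\cE(\rho^i)\ge\cJ_p\Big(\int\prod_{i=1}^p(1-e^{-\kappa\rho^i})\Big)^\gamma.
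\end{equation}

\emph{Lower bound.} By Lemma \ref{lem.energy} and dilation, there is a regular $\rho$ with $\int(1-e^{-\kappa\rho})^p>1$ and $p\,\cE(\rho)$ as close to $\cJ_p$ as we wish. Choose a finite $D$ and $\eta>0$ such that, for all large $s$,
$$\int_{\widehat D}\big(1-e^{-\kappa(\Pi_s\rho-\eta)_+}\big)^p>1+\eta.$$
Fix such an $s$ for which \eqref{replace.p} holds with $Z=D$ and $A>p\,\cE(\rho)$. Let $N$ be the smallest multiple of $s$ with $N^d\ge t$. Apply Proposition \ref{prop.lower} to each walk, with any allowed choice of $n$. With \eqref{replace.p}, this gives $\bP(|\cX_p|>t)\ge\exp(-(p\,\cE(\rho)+o(1))t^\gamma)$. Hence
\begin{equation}\label{lower}
\liminf_{t\to\infty}t^{-\gamma}\log\bP(|\cX_p|>t)\ge-\cJ_p.
\end{equation}

\emph{The case $p=\frac d{d-4}$.} Since $U_0(\cX_p)=|\cX_p|$, Proposition \ref{prop.scales} with $A=1$ and $N=\lfloor(t/M)^{1/d}\rfloor$ gives the upper bound in \eqref{known1}. With \eqref{lower}, this proves Theorem \ref{theo.crit}.

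\emph{Upper bound for $p>\frac d{d-4}$.} Let $\eps\in[0,1)$, and let $L(t)\to\infty$. If $\eps=0$, put $E_t:=\{|\cX_p|>t\}$. If $\eps>0$, require in $E_t$ also that no box $x+[0,L(t)t^{1/d})^d$ contains more than $(1-\eps)t$ points of $\cX_p$. We claim that
\begin{equation}\label{claim}
\limsup_{t\to\infty}t^{-\gamma}\log\bP(E_t)\le-\beta,\qquad\beta:=\cJ_p\,(1-\eps)^{-4/d}.
\end{equation}

Fix $q\in(\frac d{d-4},p)$, a small $\eta>0$, and $A>\beta/(1-q/p)$. Take $k$ from Proposition \ref{prop.cubes}. Take $s$ so large that \eqref{replace.p} holds and $Ck\beta/s\le\eta$, with $C$ as in \eqref{sobolev}. Let $N$ be the largest multiple of $s$ with $N^d\le t$.

Let $E_{t,Z}$ be the event that $E_t$ and $\cH_Z$ hold, and that the cubes $Q_z$, $z\in Z$, contain at least $(1-\eta)N^d$ points of $\cX_p$. Outside an event of probability $e^{-AN^{d-4}}$, the event $E_t$ implies $E_{t,Z}$ for some $1\le|Z|\le k$. By \eqref{summable}, it suffices to bound $\sup_Z\bP(E_{t,Z})/\tau(Z)^q$. Passing to subsequences, it suffices to bound this ratio along a clustered sequence.

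By \eqref{holder} and the choice of $A$, we may discard the event in \eqref{replace.p}. For large $t$ each cluster of cubes fits in a box of side $L(t)t^{1/d}$. So the numbers $\bar t_j:=\int_{\widehat D_j}\prod_i(1-e^{-\kappa\bar\rho^i(x_j+\cdot)})$ satisfy
$$\sum_j\bar t_j\ge1-2\eta,\qquad\text{and, if }\eps>0,\qquad\max_j\bar t_j\le1-\eps+2\eta.$$
These conditions define a closed set $F$ of profiles. Let $(\rho^i_j)$ be a family with profile in $F$ and total energy at most $\beta$. By \eqref{sobolev}, the numbers $t_j:=\int_{\widehat D_j}\prod_i(1-e^{-\kappa\rho^i_j})$ satisfy the same conditions with $3\eta$ in place of $2\eta$. By \eqref{variational},
$$\sum_{i,j}\cE(\rho^i_j)\ge\cJ_p\sum_jt_j^\gamma\ge\begin{cases}\cJ_p(1-3\eta)^\gamma&\text{if }\eps=0,\\ \cJ_p(1-3\eta)(1-\eps+3\eta)^{-4/d}&\text{if }\eps>0.\end{cases}$$
Applying Proposition \ref{prop.upper}, and letting $\eta\to0$, proves \eqref{claim}.

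Theorem \ref{theo.inter} follows from \eqref{lower} and \eqref{claim} with $\eps=0$. Now let $\eps>0$, and fix $\beta'\in(\cJ_p,\beta)$. For some constant choice $L(t)\equiv L$, the upper limit in \eqref{claim} is at most $-\beta'$. Otherwise, picking one sufficiently large $t$ for each integer $L$ would produce a function $L(t)\to\infty$ contradicting \eqref{claim}. Dividing by $\bP(|\cX_p|>t)$ and using \eqref{lower} proves Theorem \ref{theo.box}.\qed

\subsection{Proof of Theorem \ref{theo.range}}
\emph{The rate function.} The function $\Psi$ is convex, increasing and $1$-Lipschitz on $\R_+$. The ratio $\psi(x):=\Psi(x)/x$ increases strictly from $0$ to $\kappa$. For $\lambda>1$, the function $\rho_\lambda:=\lambda^d\rho(\lambda\,\cdot)$ has the same mass as $\rho$, and
$$\cE(\rho_\lambda)=\lambda^4\cE(\rho),\qquad\int\Psi(\rho_\lambda)=\int\rho\,\psi(\lambda^d\rho).$$
Taking $\rho=\phi$ and $\lambda$ large shows that $\cI$ is finite. Let $b\in[b_1,b_2]\subset(0,\kappa)$, and let $\rho$ be admissible for $b$, with $\cE(\rho)\le\cI(b_1)+1$. For $K>1$,
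$$\kappa-b_2\le\int\rho\,\psi(\rho)\le\psi(1/K)+\int_{\{1/K\le\rho\le K\}}\rho+K^{-\frac4{d-4}}\int\rho^{\frac d{d-4}}.$$
By \eqref{sobolev}, for some $K=K(b_1,b_2)$ the middle term is at least $(\kappa-b_2)/2$. Using \eqref{sobolev} again, we get $\cI(b)>0$. We also get $\int\Psi(\rho_\lambda)\ge\int\Psi(\rho)+\eta$, for some $\eta=\eta(\lambda,b_1,b_2)>0$. Thus $\cI(b-\eta)\le\lambda^4\cI(b)$ on $[b_1,b_2]$, and since $\cI$ is monotone it is continuous. Finally, dilation gives $\cI(b')\le(\frac{\kappa-b'}{\kappa-b})^\gamma\cI(b)$ for $b<b'<\kappa$, so $\cI$ is strictly decreasing.

By \eqref{forest}, we may intersect with $\{|\cT|=n\}$ instead of conditioning on it. Once $s$ is chosen, $N$ denotes the smallest multiple of $s$ with $N^d\ge n$. The statement for $b>\kappa$ is Proposition \ref{prop.replace}(ii) with $\Lambda=\Z^d$.

\emph{Upper bound.} Fix a small $\eta>0$ and $A>\cI(b)$. Take $\delta$ from Proposition \ref{prop.replace}, and let $k:=\lceil1/\delta\rceil$. Take $s$ so large that \eqref{replace.p} holds with $p=1$, and $CkA/s\le\eta$. On $\{|\cT|=n\}$, the set $Z:=\{z:\ell(Q_z)>\delta N^d\}$ has at most $k$ points, and at most $(Cn)^{dk}$ possible values. So we may fix it.

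Apply \eqref{replace.p} to the cubes of $Z$, and Proposition \ref{prop.replace}(ii) to their complement. Outside an event of probability $2e^{-AN^{d-4}}$,
$$\kappa n-|\cR|\le N^d\Big(\int_{\widehat Z}\Psi(\bar\rho)+2\eta\Big).$$
For large $n$, the event $|\cR|\le bn$ then forces $\int_{\widehat Z}\Psi(\bar\rho)\ge\kappa-b-3\eta$. In particular $Z$ is nonempty, and $\cH_Z$ holds by definition of $Z$. As before, we may assume that $Z$ runs along a clustered sequence. The last inequality then defines a closed set $F$ of profiles.

Let $(\rho_j)$ have profile in $F$, total mass at most $1$, and total energy at most $A$. Put $\rho:=\sum_j\rho_j$. Since $\Psi$ is superadditive, \eqref{sobolev} gives $\int\Psi(\rho)\ge\kappa-b-4\eta$. By subadditivity of $\cE$ and Lemma \ref{lem.energy},
$$\sum_j\cE(\rho_j)\ge\cE(\rho)\ge\cI(b+5\eta).$$
Proposition \ref{prop.upper}, with $p=1$ and $q=0$, and the continuity of $\cI$ give the upper bound.

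\emph{Lower bound.} By continuity of $\cI$ and Lemma \ref{lem.energy}, there is a regular $\rho$ with $\int\rho\le1$, $\int\Psi(\rho)>\kappa-b$, and $\cE(\rho)$ as close to $\cI(b)$ as we wish. Multiplying it by a constant close to one, we may assume $\int\rho<1$. Choose a finite $D$ and $\eta>0$ such that, for all large $s$,
$$\int_{\widehat D}\Psi\big((\Pi_s\rho-\eta)_+\big)\ge\kappa-b+2\eta.$$
Take $A>\cE(\rho)$ and $s$ large. Apply \eqref{replace.p} to the cubes of $D$, and the first assertion of Proposition \ref{prop.replace}(ii) to their complement. On the event of Proposition \ref{prop.lower}, and outside an event of probability $2e^{-AN^{d-4}}$,
$$\kappa n-|\cR|\ge N^d\Big(\int_{\widehat D}\Psi(\bar\rho)-2\eta\Big)\ge(\kappa-b)n.$$
Thus $\bP(|\cR|\le bn,\ |\cT|=n)\ge\exp(-(\cE(\rho)+o(1))n^\gamma)$, which completes the proof.\qed

\end{document}
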